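\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\MM{{\mathbb M}}
\newcommand\BB{{\mathbb B}}
\newcommand\HH{{\mathscr H}}
\newcommand\mm{{\mathfrak m}}
\newcommand\cc{{\mathfrak c}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[The Plancherel Formula for Pickrell Measures]
{The Plancherel Formula for Finite and Infinite Pickrell Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pickrell measures are quasi-invariant under the isometry group of the infinite
Grassmannian and define a family of its unitary representations, indexed by a complex
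number. We decompose every member of this family into irreducibles, for the real, complex
and quaternionic Grassmannians and for the four other series of compact symmetric spaces
of type $BC$. For a Grassmannian and a generic parameter, the Plancherel measure is the
restriction to an open set of the homogeneous $z$-measure on the Thoma cone, a measure
that comes from the infinite symmetric group. It is infinite exactly when the Pickrell
measure is. For the remaining parameters the spectrum is a countable union of
finite-dimensional faces of the cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Answering a question of Borodin and Olshanski \cite{BO2}, Bufetov \cite{Buf} found the
ergodic decomposition of the infinite Pickrell measures under the group
$U(\infty)\times U(\infty)$. Pickrell \cite{Pi} had introduced his measures for the sake
of harmonic analysis with respect to a larger group, the isometry group $U(2\infty)$ of the
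infinite Grassmannian, which preserves only their measure classes. In this paper we carry
out that harmonic analysis for all values of the parameter.

\subsection{Pickrell measures and their representations}
Let $V_N$ be one of the following spaces of square matrices.

\begin{center}\small
\begin{tabular}{llccc}
$V_N$ & $X_N=G_N/K_N$ & $\theta$ & $a$ & $b$\\ \hline
real, size $N$ & $O(2N)/O(N)^2$ & $1/2$ & $-1/2$ & $-1/2$\\
complex, size $N$ & $U(2N)/U(N)^2$ & $1$ & $0$ & $0$\\
quaternionic, size $N$ & $Sp(2N)/Sp(N)^2$ & $2$ & $1$ & $1$\\
complex symmetric, size $N$ & $Sp(N)/U(N)$ & $1/2$ & $0$ & $0$\\
complex skew-symmetric, size $2N$ & $SO(4N)/U(2N)$ & $2$ & $0$ & $0$\\
real skew-symmetric, size $2N+1$ & $SO(2N+1)^2/\mathrm{diag}$ & $1$ & $1/2$ & $-1/2$\\
quaternionic skew-Hermitian, size $N$ & $Sp(N)^2/\mathrm{diag}$ & $1$ & $1/2$ & $1/2$
\end{tabular}
\end{center}

In each case $V_N$ is an open subset of full measure in $X_N$. The group $G_N$ consists of
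unitary block matrices acting by
$\zeta\mapsto(g_{11}\zeta+g_{12})(g_{21}\zeta+g_{22})^{-1}$, and $K_N$ is the stabilizer
of $0$. Let $s_1,\dots,s_N$ be the singular values of $\zeta$; in the skew-symmetric cases
we take one from each pair and omit the forced zero. Set
$$
t_i=\frac{s_i^2}{1+s_i^2},\qquad f_N(\zeta)=\prod_{i=1}^N(1-t_i).
$$
Under the invariant probability measure $\mm_N$, the density of $(t_1,\dots,t_N)$ is
proportional to $\prod_{i<j}|t_i-t_j|^{2\theta}\prod_i t_i^a(1-t_i)^b$.

Embed $G_N$ in $G_{N+1}$ in the standard way and write $G=\bigcup G_N$, $K=\bigcup K_N$.
Block multiplication shows that the corner map $\pi:V_{N+1}\to V_N$ commutes with $G_N$.
Moreover, an element $g\in G_N$ multiplies $f_N\circ\pi$ and $f_{N+1}$ by the same power
of $|\det(g_{21}\pi(\zeta)+g_{22})|$. The function
$$
h_N=f_{N+1}/(f_N\circ\pi)\in(0,1]
$$
is therefore $G_N$-invariant. Since $G_N$ is transitive on $X_N$, the variables $h_N$ and
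$\pi$ are independent under $\mm_{N+1}$. The Selberg integral now gives, for $s\ge0$,
$$
\int h_N^s\,d\mm_{N+1}=\mathrm{const}\cdot
\frac{\Gamma(s+b+1+N\theta)\,\Gamma(s+a+b+2+(N-1)\theta)}
{\Gamma(s+a+b+2+(2N-1)\theta)\,\Gamma(s+a+b+2+2N\theta)}.
$$
By Landau's theorem on Mellin transforms of positive measures, the integral converges for
all $s>-\theta(N-1)$. Thus, for any real $s$ and all large $N$, suitable multiples of the
measures $f_N^s\mm_N$ are consistent. Their projective limit $\mu^{(s)}$ is the
{\it Pickrell measure}; it is finite if and only if $s>-b-1$. The construction is due to
Pickrell for complex matrices and to Neretin \cite{Ne} for the other series.

For $z\in\C$, the formula
$$
T_z(g)F(\zeta)=F(g^{-1}\zeta)\left(\frac{f_N(g^{-1}\zeta)}{f_N(\zeta)}\right)^{z},
\qquad g\in G_N,
$$
defines a unitary representation of $G$ in $\HH=L_2(\mu^{(2\re z)})$. For real $z$ it is
the quasi-regular representation. Equivalently, $\HH$ is the inductive limit of the
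$G_N$-modules $\HH_N=L_2(X_N,\mm_N)$ under the isometries
\begin{equation}\label{embed}
F\mapsto (F\circ\pi)\,h_N^z/\|h_N^z\|.
\end{equation}
We regard $\HH_N$ as a subspace of $\HH$. Given $z$, we fix $n_0$ with
$\theta(n_0-1)>2|z|+10$ and consider only levels $N\ge n_0$.

\subsection{The spherical dual and the $z$-measures}
The {\it Thoma cone} consists of the triples $\omega=(x,y,\delta)$ such that
$x_1\ge x_2\ge\dots\ge0$, $y_1\ge y_2\ge\dots\ge0$ and
$$
\gamma=\delta-\sum x_i-\theta^{-1}\sum y_j\ge0.
$$
It carries the topology of coordinatewise convergence. Let $\Omega$ be its subset
$\{y_1\le1\}$. For $\omega\in\Omega$ set
$$
\varphi_\omega(t)=e^{-\theta\gamma t}\,\frac{\prod_j(1-y_jt)}{\prod_i(1+x_it)^\theta},
\qquad \Phi_\omega=\prod_k\varphi_\omega(t_k).
$$
By Okounkov and Olshanski \cite{OO}, the functions $\Phi_\omega$ are precisely the
irreducible spherical functions of $(G,K)$. The corresponding irreducible representation
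$T^\omega$ has a unit $K$-fixed vector $\xi_\omega$, unique up to a scalar \cite{Ol1}.

The {\it content} of a box $\square=(i,j)$ of a Young diagram is
$c=c(\square)=j-1-\theta(i-1)$. For $z\notin\Z+\theta\Z$ set
$\tau=\tau(z)=|z|^2/\theta$ and
$$
Z_z(\lambda)=\frac{\prod_{\square\in\lambda}|z-c|^2}{H(\lambda)},\quad
H(\lambda)=\prod_{\square\in\lambda}
(\mathrm{arm}+\theta\,\mathrm{leg}+1)(\mathrm{arm}+\theta\,\mathrm{leg}+\theta).
$$
For $L>0$ write $\omega_L(\lambda)=L^{-1}((\lambda_i),(\theta\lambda_j'),|\lambda|)$. It
is known \cite{Ke,KOO,BO4} that $\sum_{|\lambda|=n}Z_z(\lambda)=(\tau)_n/n!$ and that,
under the normalized weights, the law of $\omega_n(\lambda)$ converges to a probability
measure $M_z$ on the simplex $\{\delta=1\}$. This is the {\it $z$-measure}; its parameters
in the usual notation are $(-z,-\bar z,\theta)$. Extend it to the cone by homogeneity:
$$
\MM_z=\frac{\delta^{\tau-1}\,d\delta}{\Gamma(\tau)}\times M_z .
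$$

\subsection{Formulation of the main results}
Set $\varkappa=(b+1)/\theta-1$. For the three Grassmannians we have $\varkappa=0$.

\begin{theorem}\label{main}
Let $z\notin\Z+\theta\Z$ and set
$$
\BB_z=\varphi_\omega(1)^{\varkappa}\,\chi_{\{y_1<1\}}\,\MM_z .
$$
Then
\begin{enumerate}
\item $T_z\simeq\int_\Omega^{\oplus}T^\omega\,d\BB_z(\omega)$;
\item the measure $\BB_z$ is finite if and only if $\mu^{(2\re z)}$ is finite, and in that
case it is proportional to the spectral measure of the vector $1\in\HH$.
\end{enumerate}
\end{theorem}

The isomorphism is written down in Proposition \ref{planch}.

Let $\Omega_{p,q}$ be the set of points of $\Omega$ with $\gamma=0$ that have exactly $p$
nonzero coordinates $x_i$ and exactly $q$ nonzero coordinates $y_j$. We equip it with the
Lebesgue measure; for $p=q=0$ this means the unit mass at the origin.

\begin{theorem}\label{degen}
If $z\in\Z+\theta\Z$, then
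$$
T_z\simeq\bigoplus_{p,q\ge0:\ q-\theta p=z}\ \int_{\Omega_{p,q}}^{\oplus}T^\omega\,d\omega .
$$
\end{theorem}

\begin{corollary}\label{disj}
For every $z\in\C$ the representation $T_z$ is multiplicity-free and is generated by its
$K$-fixed vectors. The representations $T_z$ and $T_{z'}$ are equivalent if
$z'\in\{z,\bar z\}$ and disjoint otherwise.
\end{corollary}

{\bf Remark.} For $\theta=1$, the points $x_i$ and $-y_j$ form, under $e^{-\delta}\MM_z$,
the determinantal process with the Whittaker kernel \cite{BO1}. The Plancherel measure of
the complex Grassmannian is thus the product of a determinantal measure and the
multiplicative functional $\prod_u e^{|u|}\chi_{\{u>-1\}}$, which is not integrable if
$\re z\le-1/2$. This parallels the infinite determinantal measures of \cite{Buf}, although
the kernel here is not Hermitian.

\subsection{Earlier work}
Pickrell \cite{Pi} studied the case $z=0$ for complex matrices. For the infinite symmetric
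group the problem was solved by Kerov, Olshanski and Vershik \cite{KOV}, with $M_z$,
$\theta=1$, as the spectral measure; their answer at integer points has the same form as
Theorem \ref{degen}. Strahov \cite{St} gave a similar interpretation to $M_z$ for
$\theta=1/2$. For $U(\infty)$, in the range of finite measures, see Olshanski \cite{Ol2},
Borodin and Olshanski \cite{BO3} and Gorin \cite{Go}. The three series of type $A$ are not
considered here.

In type $BC$ the closest results also concern finite measures. Olshanski and Osinenko
\cite{OlOs} constructed the spectral measure of the vector $1$ from a coherent system on
partitions, and Cuenca \cite{Cu} proved that it is determinantal when $\theta=1$. In
\cite{BO5}, the $z$-measures are obtained from the spectral measures of $U(\infty)$ as a
parameter tends to infinity. In Theorem \ref{main} the relation with the symmetric group is
an identity, with no limit transition. We do not compute correlation functions for
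$\theta\ne1$.

\subsection{Outline of the argument}
Section 2 shows that $\MM_z$ is quasi-invariant under diffeomorphisms of the line that fix
the origin. In Section 3 we find the scaling limit of the Fourier weights of $f_N^z$, whose
sum may be infinite. The limit has a density with respect to $\MM_z$, and a change of
variable turns it into $\BB_z$. In Section 4 an estimate of the Casimir operator shows that
no spectral mass escapes to infinity, and Theorem \ref{main} follows. Theorem \ref{degen}
is obtained in Section 5 by a limit transition in $z$.

\section{Quasi-invariance of the $z$-measures}

Throughout this section $z\notin\Z+\theta\Z$. The nonzero numbers among the $x_i$ and
$-y_j$ are called the {\it particles} of $\omega$. A particle $u$ has {\it charge}
$e(u)=1$ if $u>0$ and $e(u)=-1/\theta$ if $u<0$.

\subsection{Particles near the origin}

\begin{proposition}\label{small}
For $\MM_z$-almost every $\omega$ we have $\gamma=0$ and
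$$
\sum_{\{u,v\}}\min(|u|,|v|)<\infty,\qquad
\liminf_{\eta\to0}\Bigl|\sum_{|u|>\eta}e(u)\Bigr|<\infty,
$$
where the first sum runs over pairs of particles.
\end{proposition}

Proof. By homogeneity it suffices to consider $M_z$. Write
$\langle f\rangle=\gamma f(0)+\sum_u e(u)uf(u)$; this is the integral of $f$ against a
probability measure on $[-\theta,1]$. Olshanski \cite[Theorem 1.1]{Ol3} constructed a
second order differential operator $\mathscr L$, acting on polynomials in the moments
$\langle u^k\rangle$, that is symmetric in $L_2(M_z)$. In the notation $g=(uf)'$,
$\tilde g=(g-g(0))/u$, his formula (1.5) gives
\begin{multline*}
\mathscr L\langle f\rangle=
\theta\Bigl\langle\!\Bigl\langle\frac{\tilde g(u)-\tilde g(v)}{u-v}\Bigr\rangle\!\Bigr\rangle
+(1-\theta)\langle g'\rangle-2\re z\,\langle\tilde g\rangle\\
-\langle ug'\rangle-\tau\langle g-g(0)\rangle,
\end{multline*}
and the carr\'e du champ of $\mathscr L$ is
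$[\langle f_1\rangle,\langle f_2\rangle]=\langle g_1g_2\rangle-\langle g_1\rangle\langle g_2\rangle$.
By symmetry,
\begin{equation}\label{ibp}
\int F_2\,\mathscr LF_1\,dM_z=-\int[F_1,F_2]\,dM_z .
\end{equation}
Approximating by polynomials, we may use smooth functions $f$ here.

For $\eta>0$ set $J=\langle(i\eta-u)^{-1}\rangle$, so that
\begin{equation}\label{J}
-\re J=\sum_u\frac{e(u)u^2}{u^2+\eta^2},\qquad
-\im J=\frac\gamma\eta+\sum_u\frac{\eta\,|e(u)u|}{u^2+\eta^2}.
\end{equation}
Take $F_1=\langle f\rangle$ with $g(u)=u/(i\eta-u)$, and take $F_2=\bar J^2$. Testing a
loop equation against the conjugate of its leading term is a device of Bourgade, Mody and
Pain \cite{BMP}. We have $|g|\le1$, $|ug'|\le1$ and $\langle|g'|\rangle=|\im J|$, and the
function $g_2$ corresponding to $\bar J$ is $\overline{g'}$. Consequently,
$$
|\mathscr LF_1-\theta J^2|\le C(1+|J|),\qquad |[F_1,F_2]|\le4|J|^2 .
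$$
By \eqref{ibp}, $\theta\int|J|^4dM_z\le C\int(|J|^2+|J|^3)\,dM_z$. Both sides are finite
since $|J|\le1/\eta$, and therefore
$$
\sup_{\eta>0}\int|J|^4\,dM_z<\infty .
$$
The second formula in \eqref{J} now shows that $\gamma=0$ almost surely. It also shows that
the number $n_k$ of particles with $2^{-k-1}<|u|\le2^{-k}$ has second moment bounded
uniformly in $k$. Hence $\sum_k2^{-k}n_k\sum_{l\le k}n_l$ has finite expectation, which
proves that the first sum converges. Finally, \eqref{J} gives
$|\sum_{|u|>\eta}e(u)|\le2|J|$, and it remains to apply Fatou's lemma. \qed

\subsection{Removing the largest particles}
By the definition of $\MM_z$, as $L\to\infty$ we have
\begin{equation}\label{zconv}
L^{-\tau}\sum_\lambda Z_z(\lambda)\,\mathrm{Dirac}_{\omega_L(\lambda)}\to\MM_z
\end{equation}
weakly on each set $\{\delta\le R\}$. We use this in the standard extended form: one may
integrate uniformly bounded functions $F_L(\lambda)$ provided that, for almost every
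$\omega$, the relation $\omega_L(\lambda)\to\omega$ implies $F_L(\lambda)\to F(\omega)$.

If $\omega_L(\lambda)\to\omega$, then we have the weak convergence
\begin{equation}\label{cont}
\frac1L\sum_{\square\in\lambda}\mathrm{Dirac}_{c/L}\to\cc_\omega
=\gamma\,\mathrm{Dirac}_0+\Bigl(\sum_i\chi_{[0,x_i]}+\frac1\theta\sum_j\chi_{[-y_j,0]}\Bigr)du.
\end{equation}
Indeed, the first $k$ rows and columns give the first $k$ terms of the two sums. The
rescaled contents of the other boxes lie, in the limit, in $[-y_k,x_k]$.

For a point $\omega$ with $\gamma=0$, and for $\mathbf u=(u_1,\dots,u_m)$ with charges
$e_k=e(u_k)$, set
$$
D_\omega(u)=\prod_{v\in\omega}|1-v/u|^{2\theta e(u)e(v)},
$$
$$
W_z(\mathbf u)=\prod_k|u_k|^{-2e_k\re z-\theta e_k^2-1}
\prod_{k<l}\Bigl|\frac1{u_k}-\frac1{u_l}\Bigr|^{2\theta e_ke_l}.
$$

\begin{proposition}\label{remove}
Almost everywhere with respect to $\MM_z$, all the $x_i$ and $y_j$ are positive. Fix
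$p,q\ge0$, let $\mathbf u=(x_1,\dots,x_p,-y_1,\dots,-y_q)$, and let $\omega'$ consist of the
other particles. Then, on the set $x_1>\dots>x_p>x_1(\omega')$,
$y_1>\dots>y_q>y_1(\omega')$, which has full measure, we have
\begin{equation}\label{pq}
\MM_z(d\omega)=C_{p,q}(z)\,W_z(\mathbf u)\prod_kD_{\omega'}(u_k)\,
d\mathbf u\;\MM_{z+\theta p-q}(d\omega').
\end{equation}
The constants $C_{p,q}(z)$ are positive, and
$$
C_{0,1}(z)=\Gamma(1/\theta)\,\theta^{(1-2\re z)/\theta}\,|\Gamma(z/\theta)|^{-2}.
$$
\end{proposition}

Proof. Let $\lambda$ consist of a first row of length $k$ and a diagram $\mu$ below it.
Writing out the hooks of the first row and telescoping, we get
\begin{equation}\label{row}
\frac{Z_z(\lambda)}{Z_{z+\theta}(\mu)}=\frac{|(-z)_k|^2}{k!\,(\theta)_k}
\prod_{\square\in\mu}\frac{(k-c)(k-c-1+\theta)}{(k-c+\theta)(k-c-1+2\theta)}.
\end{equation}
If $\lambda$ consists of a first column of length $k$ and a diagram $\mu$ to its right,
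then, with $r=\theta(k-1)+c$,
\begin{equation}\label{col}
\frac{Z_z(\lambda)}{Z_{z-1}(\mu)}=\frac{|(z/\theta)_k|^2}{k!\,(1/\theta)_k}
\prod_{\square\in\mu}\frac{(r+1)(r+\theta)}{(r+2)(r+1+\theta)}.
\end{equation}
As $k\to\infty$, the first factors are asymptotic, respectively, to
$$
\frac{\Gamma(\theta)}{|\Gamma(-z)|^{2}}\,k^{\tau(z)-\tau(z+\theta)-1}
\quad\text{and}\quad
\frac{\Gamma(1/\theta)}{|\Gamma(z/\theta)|^{2}}\,k^{\tau(z)-\tau(z-1)-1}.
$$
The products over $\mu$ do not exceed $1$.

Suppose that $\omega_L(\mu)\to\omega'$, where $\gamma(\omega')=0$, and that
$k/L\to x>x_1(\omega')$. By \eqref{cont}, the product in \eqref{row} tends to
$$
\exp\Bigl(-2\theta\int\frac{\cc_{\omega'}(dv)}{x-v}\Bigr)=D_{\omega'}(x).
$$
The set $\{x=x_1(\omega')\}$ is null for $dx\times\MM_{z+\theta}$. Applying \eqref{zconv}
to $z$ and to $z+\theta$, we obtain \eqref{pq} with $(p,q)=(1,0)$ for the restriction of
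$\MM_z$ to $\{x_1>0\}$. In the same way, \eqref{col} gives the case $(0,1)$ for the
restriction to $\{y_1>0\}$.

Almost every $\omega$ has a particle, since $\gamma=0$ and $\delta>0$. The two cases just
proved show, by induction and for all $z\notin\Z+\theta\Z$ at once, that the set of points
with exactly $n$ particles is null for every $n$. By the last assertion of Proposition
\ref{small}, there are infinitely many particles of each sign.

We can now remove the $p+q$ particles one by one. The removal of $u$ shifts $z$ by
$\theta e(u)$, which multiplies the weight of each later particle $v$ by
$\mathrm{const}\cdot|v|^{-2\theta e(u)e(v)}$. Together with
$|1-v/u|^{2\theta e(u)e(v)}$, this gives the pair factor in $W_z$. \qed

\subsection{Change of variable}
Let $\psi$ be a $C^2$-diffeomorphism of $\R$ with $\psi(0)=0$ and $\psi'(0)=1$. It acts on
the Thoma cone by moving the particles and keeping $\gamma$. Set
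$$
Q(u,v)=\frac{1/\psi(u)-1/\psi(v)}{1/u-1/v},
$$
$$
\rho_\psi(\omega)=\prod_u\psi'(u)\Bigl(\frac{\psi(u)}u\Bigr)^{-2e(u)\re z-\theta e(u)^2-1}
\prod_{\{u,v\}}Q(u,v)^{2\theta e(u)e(v)} .
$$

\begin{proposition}\label{quasi}
These products converge absolutely $\MM_z$-almost everywhere, and
$\psi_*(\rho_\psi\MM_z)=\MM_z$.
\end{proposition}

For $\theta=1$, related results on the equivalence of Palm measures are due to Bufetov and
Qiu \cite{BQ}. Our $\psi$ moves infinitely many particles.

Proof. The function $r(u)=1/\psi(u)-1/u$ satisfies $|r(u)|\le C$ and $|r'(u)|\le C/|u|$ on
bounded sets, and
$$
Q(u,v)=1-uv\,\frac{r(u)-r(v)}{u-v}.
$$
Also, $Q$ is locally bounded away from zero. Thus, on bounded sets,
\begin{equation}\label{Qbound}
|\log Q(u,v)|\le C\min(|u|,|v|),
\end{equation}
where $C$ depends only on local bounds for $|\psi''|$ and $1/\psi'$. The one-particle
factors are $1+O(|u|)$. Convergence now follows from Proposition \ref{small}.

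Assume first that $\psi$ is the identity on $[-\varepsilon,\varepsilon]$. It then preserves
the set where exactly $p$ positive and $q$ negative particles lie outside this interval.
On this set our claim is the change of the variable $\mathbf u$ in \eqref{pq}.

In general, put $\psi_\varepsilon(u)=u+(\psi(u)-u)\vartheta(u/\varepsilon)$, where
$\vartheta$ is smooth, vanishes near $0$ and equals $1$ outside $[-1,1]$. For small
$\varepsilon$ these are diffeomorphisms, and $\psi_\varepsilon''$, $1/\psi_\varepsilon'$
are locally bounded uniformly in $\varepsilon$. By \eqref{Qbound} and dominated
convergence, $\rho_{\psi_\varepsilon}\to\rho_\psi$ almost everywhere. We also have
$\psi_\varepsilon\omega\to\psi\omega$. Fatou's lemma gives
$\psi_*(\rho_\psi\MM_z)\le\MM_z$. The same inequality holds for $\psi^{-1}$. Since
$\rho_{\psi^{-1}}(\psi\omega)\rho_\psi(\omega)=1$, both are equalities. \qed

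\section{Convergence of the Fourier weights}

\subsection{The weights at a finite level}
We have $\HH_N=\bigoplus_\lambda\HH_{N,\lambda}$, where $\lambda$ runs over diagrams with
at most $N$ rows, and the summands are pairwise inequivalent irreducible $G_N$-modules. The
spherical function $\Phi^N_\lambda\in\HH_{N,\lambda}$ is the multivariate Jacobi polynomial
in $t_1,\dots,t_N$, normalized to equal $1$ at $t=0$; see \cite{HS,OO}. Write
$$
\sigma=a+b+1,\qquad l_i=\lambda_i+\theta(N-i),\qquad
A(x)=\frac{x\,\Gamma(x+\theta)}{\Gamma(x+1-\theta)} .
$$
By the norm and evaluation formulas of Heckman and Opdam \cite{HS}, the dimension
$d^N_\lambda=\|\Phi^N_\lambda\|^{-2}$ is proportional to
\begin{equation}\label{dim}
\prod_{i<j}A(l_i-l_j)A(l_i+l_j+\sigma)
\prod_i\frac{(2l_i+\sigma)\Gamma(l_i+\sigma)\Gamma(l_i+a+1)}{\Gamma(l_i+b+1)\Gamma(l_i+1)} .
\end{equation}
We also need the following Selberg-type integral \cite{OlOs,Zh}, valid for $\re z\ge0$:
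\begin{equation}\label{alpha}
\frac{\int f_N^z\Phi^N_\lambda\,d\mm_N}{\int f_N^z\,d\mm_N}
=\prod_{\square\in\lambda}\frac{z-c}{z+\sigma+1+2\theta(N-1)+c}.
\end{equation}
Denote the right-hand side by $\alpha^N_\lambda(z)$. It has no poles in the half-plane
$\re z>-\theta(N-1)$. For $z\notin\Z+\theta\Z$ and $N\ge n_0$ introduce the
{\it Fourier weights}
$$
w_N(\lambda)=d^N_\lambda\,|\alpha^N_\lambda(z)|^2>0 .
$$

For a box $\square$ write $X=X(\square)=\theta(N-1)+c\in\Z_++\theta\Z_+$. Set
$$
A_1(x)=\frac{A(x+1)}{A(x)}=\frac{(x+1)(x+\theta)}{x(x+1-\theta)},\qquad
A_2(x)=\frac{A_1(x+1)}{A_1(x)},
$$
\begin{multline*}
U_N(X)=\frac{(X+\sigma+\theta N)(X+\sigma+1+\theta(N-1))}{|X+\sigma+1+\theta(N-1)+z|^2}\\
\times\frac{(X+\theta)(X+a+1)(2X+\sigma+2)(2X+\sigma+1-\theta)}
{(X+\sigma+1-\theta)(X+b+1)(2X+\sigma+1)(2X+\sigma+\theta)} .
\end{multline*}
At $X=0$ the two factors $\sigma+1-\theta$ are cancelled.

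\begin{proposition}\label{boxes}
We have
$$
w_N(\lambda)=Z_z(\lambda)\prod_{\square\in\lambda}U_N(X)
\prod_{\{\square,\square'\}}A_2(X+X'+\sigma),
$$
where the last product runs over unordered pairs of distinct boxes of $\lambda$.
\end{proposition}

Proof. By continuity we may take $a$, $b$ generic. Divide each of the three products in
\eqref{dim} by its value at the empty diagram. By the hook formula for Jack polynomials
\cite[VI.10]{Ma}, the factors $A(l_i-l_j)$ give
$H(\lambda)^{-1}\prod_\square(X+\theta)(X+1)$. Adding a box changes one of the $l_i$ from
$X$ to $X+1$. The product over $i$ therefore gives
$$
\prod_\square\frac{(2X+\sigma+2)(X+\sigma)(X+a+1)}{(2X+\sigma)(X+b+1)(X+1)},
$$
and the factors $A(l_i+l_j+\sigma)$ give
$$
\prod_\square\frac{\prod_{k=0}^{N-1}A_1(X+\sigma+\theta k)}{A_1(2X+\sigma)}
\prod_{\{\square,\square'\}}A_2(X+X'+\sigma).
$$
To check the last expression, note that the pairs of boxes within the row $i$ telescope to
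the product, over this row, of $A_1(2X+\sigma)/A_1(X+\sigma+\theta(N-i))$. Finally,
$$
\prod_{k=0}^{N-1}A_1(X+\sigma+\theta k)
=\frac{(X+\sigma+\theta N)(X+\sigma+1+\theta(N-1))}{(X+\sigma)(X+\sigma+1-\theta)} .
$$
Multiplying these expressions by $|\alpha^N_\lambda(z)|^2$, we obtain the claim. \qed

\subsection{The scaling limit}
From now on $L=\theta N$. Let $\Psi$ be the homeomorphism of $\Omega$ that sends each
particle $u$ to $u(2+u)$ and $\gamma$ to $2\gamma$. Set
$\Omega_R=\Psi(\Omega\cap\{\delta\le R\})$. The map $\Psi$ enters through the theorem of
Okounkov and Olshanski \cite[Theorem 1.4]{OO}:
\begin{equation}\label{OO}
\omega_L(\lambda)\to\omega\quad\Longrightarrow\quad
\Phi^N_\lambda\to\Phi_{\Psi\omega}\ \text{ uniformly on each }G_k .
\end{equation}

\begin{proposition}\label{limit}
Let $z\notin\Z+\theta\Z$. As $N\to\infty$, we have, weakly on each set $\{\delta\le R\}$,
$$
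(L/2)^{-\tau}\sum_\lambda w_N(\lambda)\,\mathrm{Dirac}_{\omega_L(\lambda)}
\to(\Psi^{-1})_*\BB_z .
$$
\end{proposition}

Proof. In all seven cases $\sigma+1\ge\theta$, so the factors in Proposition \ref{boxes}
are positive. Expanding them, we have, uniformly in $N$, $X$ and $X'$,
\begin{equation}\label{exp1}
\log U_N(X)=\frac{\theta-2b-1}{1+X}+\frac{\theta-1-2\re z}{X+L}+O\bigl((1+X)^{-2}\bigr),
\end{equation}
\begin{equation}\label{exp2}
\log A_2(X+X'+\sigma)=-\frac{2\theta}{(1+X+X')^2}+O\bigl((1+X+X')^{-3}\bigr).
\end{equation}

We first show that no mass accumulates at $y_1=1$. Let $|\lambda|\le RL$. Then $\lambda$
has $k\le2\theta R$ columns longer than $N/2$, and all its other boxes have $X\ge L/2$.
Hence the error terms in \eqref{exp1} and \eqref{exp2} have bounded sum. So do the second
terms in \eqref{exp1}, and the first terms coming from outside the long columns.

Let the $j$-th column be long, and set $\eta_j=(N-\lambda'_j+1)/N$. Over this column, the
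first terms in \eqref{exp1} add up to $\theta^{-1}(\theta-2b-1)\log(1/\eta_j)+O(1)$. Over
the pairs of its boxes, the main terms in \eqref{exp2} add up to
$-\theta^{-1}\log(1/\eta_j)+O(1)$. The other main terms in \eqref{exp2} are negative.
Therefore
$$
w_N(\lambda)\le C_R\,Z_z(\lambda)\prod_{j\le k}\eta_j^{(2b+2)/\theta-1}.
$$
Let $\mu$ be what remains after the long columns are removed. By \eqref{col},
$$
Z_z(\lambda)\le C_RN^{\tau(z)-\tau(z-k)-k}Z_{z-k}(\mu),
$$
and the sum of $Z_{z-k}(\mu)$ over $|\mu|\le RL$ is $O(N^{\tau(z-k)})$. Summing over the
lengths of the long columns, we obtain, for $\eta<1/2$,
\begin{equation}\label{edge}
\limsup_{N\to\infty}\ L^{-\tau}\sum_{|\lambda|\le RL,\ \lambda'_1\ge(1-\eta)N}w_N(\lambda)
\le C_R\,\eta^{(2b+2)/\theta}.
\end{equation}

On the set $\{\delta\le R,\ y_1\le1-\eta\}$ the ratio $w_N/Z_z$ is uniformly bounded. By
\eqref{cont}, \eqref{exp1} and \eqref{exp2}, as $\omega_L(\lambda)\to\omega$ it tends to
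\begin{multline*}
\Xi(\omega)=\exp\Bigl((\theta-2b-1)\int\frac{\cc_\omega(du)}{1+u}
+(\theta-1-2\re z)\int\frac{\cc_\omega(du)}{2+u}\\
-\theta\iint\frac{\cc_\omega(du)\cc_\omega(dv)}{(2+u+v)^2}\Bigr).
\end{multline*}
By \eqref{zconv} and \eqref{edge}, the weights $L^{-\tau}w_N$ converge to
$\Xi\chi_{\{y_1<1\}}\MM_z$.

It remains to change the variable. For $\psi(u)=u+u^2/2$ we have
$$
Q(u,v)=\frac{2(2+u+v)}{(2+u)(2+v)}
=\exp\Bigl(-\int_0^u\!\!\int_0^v\frac{ds\,dt}{(2+s+t)^2}\Bigr),
$$
and, in particular, $Q(u,u)=(1+u)(1+u/2)^{-2}$. When $\gamma=0$, we have
$\int f\,d\cc_\omega=\sum_ue(u)\int_0^uf$. Writing $e=e(u)$, we get
\begin{multline*}
\Xi=\prod_u(1+u)^{(\theta-2b-1)e+\theta e^2}(1+u/2)^{(\theta-1-2\re z)e-2\theta e^2}\\
\times\prod_{\{u,v\}}Q(u,v)^{2\theta e(u)e(v)} .
\end{multline*}
Both charges satisfy $\theta e^2=(\theta-1)e+1$. Consequently,
$$
\Xi(\omega)/\rho_\psi(\omega)=\prod_u(1+u)^{2(\theta-b-1)e}
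=\varphi_{\Psi\omega}(1)^\varkappa .
$$
For each $\eta>0$, the map $\psi$ coincides on $[-1+\eta,\infty)$ with a diffeomorphism of
$\R$, so Proposition \ref{quasi} applies. Finally, $\Psi$ is $\psi$ followed by the
dilation by $2$, which takes $\MM_z$ to $2^{-\tau}\MM_z$. Thus
$\Psi_*(\Xi\chi_{\{y_1<1\}}\MM_z)=2^{-\tau}\BB_z$. \qed

\section{Tightness and the proof of Theorem \ref{main}}

In any unitary $G_n$-module, let $\Pi^n_\lambda$ be the projection onto the isotypic
component of type $\HH_{n,\lambda}$. The half-plane
$$
\mathscr D=\{z':\ 2\re z'>4-\theta(n_0-1)\}
$$
contains our parameter $z$. For $n_0\le n\le N$, let $\pi$ denote the corner map from $V_N$
to $V_n$, and let $h=f_N/(f_n\circ\pi)$. This function is the product of the independent
variables $h_n,\dots,h_{N-1}$. Hence $h^z$ and $h^{z-1}$ are holomorphic functions of
$z\in\mathscr D$ with values in $\HH_N$.

\subsection{Tightness}

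\begin{proposition}\label{tight}
For every $F\in\HH_n$ we have, locally uniformly in $z\in\mathscr D$,
$$
\lim_{R\to\infty}\ \sup_{N\ge n+2}\ \sum_{|\nu|>RN}\|\Pi^N_\nu F\|^2=0 .
$$
\end{proposition}

Proof. By density we may take $F$ smooth with compact support in $V_n$. Its image in
$\HH_N$ is $F_N=(F\circ\pi)h^z/\|h^z\|$.

First let $N=n+2$, and let $Y$ belong to the Lie algebra of $G_N$. The vector field $Y$ is
quadratic in $\zeta$, and $Y\log f_N$ is linear in $\zeta$. On the support of $F\circ\pi$
we have $1+\|\zeta\|^2\le 1/f_N\le C/h$. Hence, pointwise on $V_N$,
$$
\bigl|Y\bigl((F\circ\pi)h^z\bigr)\bigr|\le C(1+|z|)\,h^{\re z-1}.
$$
If $\re z>1$, our function and its derivatives vanish at infinity. It then extends by zero
to a $C^1$-function on $X_N$, and its pointwise derivative is its derivative in the sense
of distributions on $X_N$. The last statement persists for all $z\in\mathscr D$ by analytic
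continuation. Thus $\|YF_{n+2}\|$ is finite and locally bounded in $z$.

Now let $N\ge n+2$. The Lie algebra of $G_N$ has a standard basis, orthonormal for the form
$\re\tr(Y_1Y_2^*)$, that consists of $O(N^2)$ matrices, each involving at most two of the
indices $1,\dots,N$. (In the skew-symmetric cases an index stands for a pair of
coordinates.) Permutations of the indices $n+1,\dots,N$ belong to $K_N$ and fix $F_N$. They
take any element of the basis to a vector of norm $1$ in the Lie algebra of $G_{n+2}$.
Since the embeddings \eqref{embed} are equivariant isometries, we conclude that
$\sum_Y\|YF_N\|^2\le CN^2$.

Up to a factor independent of $N$, the Casimir operator $-\sum_YY^2$ acts on $\HH_{N,\nu}$
by the scalar
$$
\sum_i\nu_i\bigl(\nu_i+\sigma+2\theta(N-i)\bigr)\ge\theta(N-1)|\nu|,
$$
where we used Chebyshev's sum inequality. Therefore
$\sum_\nu|\nu|\,\|\Pi^N_\nu F\|^2\le CN$, and the proposition follows. \qed

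\subsection{The Plancherel isomorphism}
We recall a standard fact, cf. \cite{Ol2}.

\begin{proposition}\label{invsub}
Let $\BB$ be a $\sigma$-finite measure on $\Omega$. Every closed invariant subspace of
$\int^\oplus T^\omega d\BB$ consists of the fields supported on some Borel set.
\end{proposition}

Proof. The $K$-fixed vectors form a cyclic subspace, which we identify with $L_2(\BB)$. The
compression of $g\in G$ to it is the multiplication by $\Phi_\omega(g)$. These functions of
$\omega$ are continuous and separate points, so they generate $L_\infty(\BB)$. The
projection onto an invariant subspace preserves $L_2(\BB)$ and commutes with them. It thus
acts on $L_2(\BB)$, and then by cyclicity on the whole space, as the multiplication by a
characteristic function. \qed

For $z\in\mathscr D$ and $N\ge n_0$ set
$$
r_N=\prod_{k=n_0}^{N-1}\frac{\int h_k^z\,d\mm_{k+1}}{\|h_k^z\|},\qquad
v^N_\nu=r_N\,\alpha^N_\nu(z)\,d^N_\nu\,\Phi^N_\nu\in\HH_{N,\nu}.
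$$

\begin{proposition}\label{planch}
Let $z\notin\Z+\theta\Z$. There exists $C>0$ such that the correspondence
$$
v^n_\lambda\mapsto C\,(\Pi^n_\lambda\xi_\omega)_{\omega\in\Omega},\qquad n\ge n_0,
$$
extends to a unitary equivalence between $T_z$ and $\int^\oplus T^\omega d\BB_z$.
\end{proposition}

Proof. We begin with the relation
\begin{equation}\label{coh}
\Pi^N_\nu v^n_\lambda=\Pi^n_\lambda v^N_\nu,\qquad n_0\le n\le N .
\end{equation}
For $\re z\ge0$, apply the commuting projections $\Pi^n_\lambda$ and $\Pi^N_\nu$ to the
identity $(f_n^z\circ\pi)h^z=f_N^z$. By \eqref{alpha} we get
$$
\alpha^n_\lambda d^n_\lambda\,\Pi^N_\nu\bigl((\Phi^n_\lambda\circ\pi)h^z\bigr)
=\Bigl(\int h^z\,d\mm_N\Bigr)\alpha^N_\nu d^N_\nu\,\Pi^n_\lambda\Phi^N_\nu .
$$
Both sides are holomorphic in $\mathscr D$, and \eqref{coh} follows. In particular
$r_N\ne0$, because $v^{n_0}_\varnothing\neq0$. Hence all the $v^n_\lambda$ are nonzero, and
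they generate $\HH$ under $G$.

Let $T^\nu$ be the representation of $G_N$ in $\HH_{N,\nu}$, with unit spherical vector
$\xi_\nu$. By \eqref{coh}, for $g\in G$ and all large $N$ we have
\begin{equation}\label{sum}
\langle T_z(g)v^n_\lambda,v^m_\mu\rangle=|r_N|^2\sum_\nu w_N(\nu)\,
\langle T^\nu(g)\Pi^n_\lambda\xi_\nu,\Pi^m_\mu\xi_\nu\rangle .
\end{equation}
The last bracket has modulus at most $1$. It is the integral of
$\Phi^N_\nu(g_2^{-1}gg_1)$ over $(g_1,g_2)\in G_n\times G_m$ against a fixed continuous
function. By \eqref{OO} and Proposition \ref{limit}, the terms of \eqref{sum} with
$|\nu|\le RL$ contribute
$$
C_N\Bigl(\int_{\Omega_R}\langle T^\omega(g)\Pi^n_\lambda\xi_\omega,\Pi^m_\mu\xi_\omega\rangle
\,d\BB_z+o(1)\Bigr),\qquad C_N=|r_N|^2(L/2)^\tau .
$$
By the Cauchy--Schwarz inequality, \eqref{coh} and Proposition \ref{tight}, the other terms
contribute at most $\varepsilon(R)$, uniformly in $N$, where $\varepsilon(R)\to0$ as
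$R\to\infty$.

The vector $\xi_\omega$ is $K_n$-fixed, so $\sum_\lambda\Pi^n_\lambda\xi_\omega=\xi_\omega$.
We can therefore choose $\lambda$ so that
$I_R=\int_{\Omega_R}\|\Pi^n_\lambda\xi_\omega\|^2d\BB_z$ is positive for large $R$. Take
$g=1$ and $(m,\mu)=(n,\lambda)$. We see that the sequence $C_N$ is bounded and that each of
its limit points $C_\infty$ satisfies
$$
\|v^n_\lambda\|^2-\varepsilon(R)\le C_\infty I_R\le\|v^n_\lambda\|^2 .
$$
Letting $R\to\infty$, we find that $C_N$ has a positive limit $C^2$.

Now let $N\to\infty$ and then $R\to\infty$ in \eqref{sum}, with arbitrary indices. We
obtain
$$
\langle T_z(g)v^n_\lambda,v^m_\mu\rangle=C^2\int_\Omega
\langle T^\omega(g)\Pi^n_\lambda\xi_\omega,\Pi^m_\mu\xi_\omega\rangle\,d\BB_z .
$$
Our correspondence thus extends to an intertwining isometry. The fields
$\Pi^n_\lambda\xi_\omega$ have no common zero, so it is onto by Proposition \ref{invsub}.
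\qed

\medskip
Proof of Theorem \ref{main}. The first claim is Proposition \ref{planch}. If
$2\re z>-b-1$, then $f_n^z\in\HH_n$ represents a multiple of the vector $1\in\HH$. It is
also a multiple of $\sum_\lambda v^n_\lambda$, so its image is a multiple of the field
$\xi_\omega$. Hence $\BB_z$ is finite and proportional to the spectral measure of $1$. If
$2\re z\le-b-1$, use \eqref{pq} with $(p,q)=(1,0)$. For fixed $\omega'$, the density of
$x_1$ under $\BB_z$ behaves at infinity as $x_1^{-2\re z-b-2}$, and $\BB_z$ is infinite.
\qed

\section{Degenerate parameters and disjointness}

\subsection{Convergence of Plancherel measures and the proof of Theorem \ref{degen}}

\begin{proposition}\label{point}
As $\varepsilon\to0$, the measures $\BB_{i\varepsilon}$ converge, weakly on each set
$\{\delta\le R\}$, to the unit mass at the origin.
\end{proposition}

Proof. For $\MM_{i\varepsilon}$ this is clear, since
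$\MM_{i\varepsilon}\{\delta\le\eta\}=\eta^\tau/\Gamma(\tau+1)\to1$ for every $\eta>0$. The
density $\varphi_\omega(1)^\varkappa$ is continuous and bounded on
$\{\delta\le R,\ y_1\le1/2\}$ and equals $1$ at the origin.

On $\{\delta\le R,\ 1/2<y_1<1\}$ use \eqref{pq} with $(p,q)=(0,1)$. We have
$$
D_{\omega'}(-y_1)\le\prod_j(1-y_j(\omega'))^{2/\theta},\qquad \varkappa\ge-1/2 .
$$
Hence $D_{\omega'}(-y_1)\varphi_{\omega'}(1)^\varkappa$ is bounded, while
$(1-y_1)^\varkappa$ is integrable. The measure of our set is therefore
$O(C_{0,1}(i\varepsilon))=O(\varepsilon^2)$. \qed

\medskip
Fix $z\in\Z+\theta\Z$. The nonnegative integer solutions of $q-\theta p=z$ form an infinite
sequence $(p_k,q_k)$, $k\ge0$, strictly increasing in both coordinates. Take $n\ge n_0$ and
a diagram $\lambda$ with at most $n$ rows. Let $k=k(\lambda)$ be the least index such that
the box $(p_k+1,q_k+1)$ is not in $\lambda$. Write $(p,q)=(p_k,q_k)$ and
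$$
\Lambda(\omega)=\|\Pi^n_\lambda\xi_\omega\|^2=d^n_\lambda\int\Phi_\omega\Phi^n_\lambda\,d\mm_n .
$$
Set $\Delta(\omega)=1$ if $k=0$, and
$\Delta(\omega)=\sum_{i>p_{k-1}}x_i+\theta^{-1}\sum_{j>q_{k-1}}y_j$ if $k\ge1$.

\begin{proposition}\label{face}
\begin{enumerate}
\item The function $\Lambda$ is positive almost everywhere on $\Omega_{p,q}$.
\item We have $\Lambda\le C\Delta$ on $\Omega\cap\{\gamma=0\}$.
\item There exists $\beta>0$ such that
$\Delta(\mathbf u)W_z(\mathbf u)\le C_R\prod_l|u_l|^{\beta-1}$ on
$\Omega_{p,q}\cap\{\delta\le R\}$.
\end{enumerate}
\end{proposition}

Proof. Let $P_\mu$ be the Jack functions. Let $P_\mu(\omega)$ be their values when the
first power sum is set equal to $\delta$ and the $m$-th one, $m\ge2$, to $\sum_ue(u)u^m$.
The function $P_\mu(\omega)$ vanishes identically on $\Omega_{p',q'}$ if and only if
$(p'+1,q'+1)\in\mu$; see \cite{SV}.

For small $\omega$, the Cauchy identity \cite{Ma} expands $\Phi_\omega$ in the products
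$P_\mu(\omega)P_\mu(t)$, with nonzero coefficients. By the binomial formula
\cite[Proposition 2.3]{OO}, the transition matrix between the $\Phi^n_\lambda$ and the
$P_\mu(t)$ is triangular with respect to inclusion of diagrams. Thus, near the origin,
$$
\Lambda(\omega)=\sum_{\mu\supset\lambda}c_\mu P_\mu(\omega),\qquad c_\lambda\ne0 .
$$
The function $\Lambda$ is real-analytic on each $\Omega_{p',q'}$. This proves the first
claim, and shows that $\Lambda=0$ on the closure of $\Omega_{p_{k-1},q_{k-1}}$ if $k\ge1$.
Deleting a particle $u$ changes $\Phi_\omega(t_1,\dots,t_n)$ by at most $C|u|$, and the
second claim follows.

For the third claim we may assume $m=p+q\ge1$. Order the particles so that
$|u_1|\ge\dots\ge|u_m|$. Set $\rho_0=|u_1|$, $\rho_l=|u_{l+1}/u_l|$ and
$\tau_l=\tau(z+\theta(e_1+\dots+e_l))$. Then $\tau_l\ge0$ and $\tau_m=0$. For $j<l$ we have
$|1-u_l/u_j|^{2\theta e_je_l}\le1$, whence
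$$
W_z(\mathbf u)\prod_l|u_l|\le\prod_{l=1}^m|u_l|^{\tau_{l-1}-\tau_l}
=\prod_{l=0}^{m-1}\rho_l^{\tau_l}.
$$
Suppose that $\tau_l=0$ for some $l<m$, and take the largest such $l$. Then $u_1,\dots,u_l$
consist of $p_j$ positive and $q_j$ negative particles for some $j<k$, so that
$\Delta\le C|u_{l+1}|=C\rho_0\cdots\rho_l$. In all cases, after multiplication by $\Delta$
every $\rho_l$ enters our bound with a positive exponent. The bound is thus at most a
constant times a positive power of $\rho_0\cdots\rho_{m-1}=|u_m|$, and the claim follows.
\qed

\medskip
Proof of Theorem \ref{degen}. Let $v=\Phi^n_\lambda/\|\Phi^n_\lambda\|\in\HH_n$ and
$\Lambda_g(\omega)=\langle T^\omega(g)\Pi^n_\lambda\xi_\omega,\Pi^n_\lambda\xi_\omega\rangle$.
The function $\Lambda_g$ is continuous, and $|\Lambda_g|\le\Lambda$. By Proposition
\ref{planch}, for small $\varepsilon>0$ we have
\begin{equation}\label{ratio}
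\langle T_{z+i\varepsilon}(g)v,v\rangle
=\frac{\int\Lambda_g\,d\BB_{z+i\varepsilon}}{\int\Lambda\,d\BB_{z+i\varepsilon}} .
\end{equation}
The left-hand side is continuous at $\varepsilon=0$ by \eqref{embed}. Since Proposition
\ref{tight} is locally uniform in the parameter, the normalized measures
$\Lambda\,d\BB_{z+i\varepsilon}$ form a tight family.

The function $W_z$ depends only on $\re z$. Therefore \eqref{pq} gives
$$
\frac{\BB_{z+i\varepsilon}(d\omega)}{C_{p,q}(z+i\varepsilon)}
=\prod_lD_{\omega'}(u_l)\;\BB^{p,q}(d\mathbf u)\,\BB_{i\varepsilon}(d\omega'),
$$
where $\BB^{p,q}=\varphi_{\mathbf u}(1)^\varkappa W_z(\mathbf u)\,d\mathbf u$ is a measure
on $\Omega_{p,q}$ equivalent to the Lebesgue measure. We claim that, on the domain of this
formula,
\begin{equation}\label{dom}
\Lambda(\omega)\prod_lD_{\omega'}(u_l)\le C\Delta(\mathbf u).
\end{equation}
Each factor $D_{\omega'}(u_l)$ is at most $1$, which settles the case $k=0$. If $k\ge1$,
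then $\Delta(\omega)=\Delta(\mathbf u)+\delta(\omega')$. The particles of $\omega'$ have
modulus at most $r=\max(x_p,y_q)$, so
$D_{\omega'}(x_p)\le\exp(-\theta\delta(\omega')/r)$. Consequently,
$\delta(\omega')D_{\omega'}(x_p)\le r/\theta\le C\Delta(\mathbf u)$, and \eqref{dom}
follows from the second claim of Proposition \ref{face}.

By the third claim, $\Delta$ is $\BB^{p,q}$-integrable on bounded sets. On each set
$\{\delta\le R\}$ we can therefore pass to the limit, first in $\omega'$ by Proposition
\ref{point}, and then in $\mathbf u$ by dominated convergence. By tightness, \eqref{ratio}
turns into
$$
\langle T_z(g)v,v\rangle=\frac{\int\Lambda_g\,d\BB^{p,q}}{\int\Lambda\,d\BB^{p,q}} .
$$
Since $\Lambda>0$ almost everywhere, Proposition \ref{invsub} shows that the
subrepresentation generated by $v$ is equivalent to
$\int^\oplus_{\Omega_{p,q}}T^\omega d\omega$.

As $n$ and $\lambda$ vary, these subrepresentations span $\HH$, and $k(\lambda)$ takes all
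values. Subrepresentations with different $k$ are disjoint, hence orthogonal. Finally, as
in \cite{KOV}, the commutant of $T_z$ is commutative. Indeed, the compressions of two of
its elements to the multiplicity-free module $\HH_N$ commute, and they converge strongly as
$N\to\infty$. Equivalent subrepresentations therefore coincide, and the theorem is proved.
\qed

\subsection{Proof of Corollary \ref{disj}}
Only disjointness remains to be checked, that is, mutual singularity of the spectral types
for $z'\notin\{z,\bar z\}$. The faces $\Omega_{p,q}$ are pairwise disjoint and, by
Proposition \ref{remove}, null for every $\MM_z$. We may thus assume that
$z,z'\notin\Z+\theta\Z$, and it suffices to show that $M_z\perp M_{z'}$. We follow the
argument given in \cite{KOV} for $\theta=1$.

By \cite{Ke,KOO}, the normalized weights $Z_z$ are the marginals of a random growing
sequence of diagrams $\lambda(n)$, $|\lambda(n)|=n$. Its law is the mixture, with respect
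to $M_z$, of laws that do not depend on $z$, and its backward transition probabilities do
not depend on $z$ either. If $M_z$ and $M_{z'}$ are not singular, then neither are the laws
of the two sequences. With positive probability, their likelihood ratio
$$
\frac{(\tau(z))_n}{(\tau(z'))_n}\prod_{\square\in\lambda(n)}\frac{|z'-c|^2}{|z-c|^2}
$$
then has a finite positive limit. On this event, $|z'-c_n|/|z-c_n|\to1$, where $c_n$ is the
content of the $n$-th added box.

All the $x_i$ are positive, so almost surely every box is eventually added. Since $\theta$
is rational, every integer occurs among the $c_n$ infinitely often. Hence $|z'-c|=|z-c|$
for all $c\in\Z$, which forces $z'\in\{z,\bar z\}$. \qed

\end{document}
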